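\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dom}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sq}[1]{[\![#1]\!]}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Differential Operators with Measurable Coefficients]{Differential Operators with Measurable Coefficients Subject to Arbitrary Boundary Conditions: $H^\infty$-Calculus and Maximal Regularity}
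\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider systems of arbitrary order in non-divergence form with bounded measurable coefficients, acting in power weighted $L_p$-spaces on $\R^d$ or on a Lipschitz domain. We prove that every invertible sectorial realization whose domain lies in the corresponding Sobolev space has a bounded $H^\infty$-calculus of the same angle. The boundary conditions are arbitrary and may be nonlocal. For such operators, generation of a stable analytic semigroup therefore implies maximal regularity, for every $p\in(1,\infty)$. In particular, the H\"older continuity of the coefficients can be removed from the theorem of Denk, Dore, Hieber, Pr\"uss and Venni for elliptic systems.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is \cite{Lin}, where maximal regularity for second order parabolic problems with rough Dirichlet data is derived from the $H^\infty$-calculus of the underlying elliptic operator. The calculus also identifies the domains of fractional powers and yields stochastic maximal regularity \cite{HNVW3,NVW}. Its drawback is that the known proofs usually ask more of the coefficients than the resolvent estimates do. We show that nothing more is needed.

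Abstractly, there is a real gap. A sectorial operator on a Hilbert space need not have a bounded $H^\infty$-calculus, and the calculus can be destroyed by a small relatively bounded perturbation \cite{MY}. Brezis asked whether the generator of an analytic semigroup on $L_p$ has maximal regularity, and Kalton and Lancien \cite{KL} showed that the answer is negative for $p\neq2$. These counterexamples are not differential operators.

To describe our result, consider the problem
\[
\partial_tu+\cA u=f\quad\text{on }\R_+\times\dom,\qquad u(0)=0,\qquad\qquad \cA=\sum_{|\alpha|\le m}a_\alpha(x)\partial^\alpha,
\]
together with boundary conditions. Here $\dom\subset\R^d$ is open, $m\ge1$, and $a_\alpha\in L_\infty(\dom;\C^{N\times N})$. The basic space is $X=L_p(\dom,w_\gamma;\C^N)$, where $w_\gamma=\dist(\,\cdot\,,\partial\dom)^\gamma$, and $w_\gamma=1$ if $\dom=\R^d$. A \emph{realization} of $\cA$ is a closed operator $A$ in $X$ with
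\[
C_c^\infty(\dom;\C^N)\subset D(A)\subset W^m_{p,\mathrm{loc}}(\dom;\C^N),\qquad Au=\cA u .
\]
The boundary conditions are encoded in the choice of $D(A)$. For classical boundary conditions and $\gamma=0$ the following is known.

\begin{thm}[{\cite[Theorem~8.2]{DHP}, \cite{DDHPV}}]\label{thm:known}
Let $p\in(1,\infty)$, let $m$ be even and let $\dom$ be a $C^m$-domain with compact boundary. Suppose that the top order coefficients are continuous on $\overline\dom$, with limits at infinity if $\dom$ is unbounded. Let $\mathcal B_1,\dots,\mathcal B_{m/2}$ be boundary operators of orders $m_j<m$ with $C^{m-m_j}$-coefficients. Suppose that $\cA$ is parameter-elliptic of angle $\phi_0<\pi$ and that the Lopatinskii--Shapiro condition holds for this angle. Let $A$ be the realization in $L_p$ with domain $\{u\in W^m_p:\mathcal B_ju=0\text{ for all }j\}$, and let $\phi\in(\phi_0,\pi)$. Then for large $\lambda$:
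\begin{enumerate}[(a)]
\item $\lambda+A$ is invertible and sectorial, even $R$-sectorial, of angle at most $\phi$;
\item if the top order coefficients are moreover bounded and uniformly H\"older continuous, then $\lambda+A$ has a bounded $H^\infty$-calculus of angle at most $\phi$.
\end{enumerate}
\end{thm}

Part (b) goes back to Seeley \cite{See} for smooth coefficients; see also \cite{PS,AHS}. In the absence of a boundary, Duong and Simonett \cite{DS} obtained the calculus for uniformly continuous coefficients, and Duong and Yan \cite{DY} for second order operators with VMO coefficients. Real measurable coefficients on $\R^d$ are studied in \cite{EHH}, in an $L_2$-space weighted by an adjoint solution. The results on the calculus with power weights in \cite{Lin,LV,LLRV,Ro} concern the Laplacian or coefficients with some smoothness. Solvability in Sobolev spaces, on the other hand, is known for much rougher coefficients \cite{KK,DK,DG}. As far as we know, it has been open whether (b) holds for continuous coefficients under general boundary conditions.

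Two earlier results are closest to ours in spirit. Kunstmann \cite{Ku} proved, for measurable coefficients on $\R^d$, that generation of an analytic semigroup implies maximal regularity when $p$ lies in a range depending on $d$ and $m$. Hyt\"onen, McIntosh and Portal \cite{HMP1,HMP2} proved, for perturbed first order systems of Dirac type on $\R^d$, that $R$-bisectoriality for an interval of exponents implies a bounded calculus.

Our main result is Theorem~\ref{thm:main}. It contains the following statement.

\begin{thm}\label{thm:intro}
Let $\dom$ be $\R^d$ or a Lipschitz domain, let $p\in(1,\infty)$ and $\gamma\in(-1,\infty)$, and let $a_\alpha\in L_\infty(\dom;\C^{N\times N})$. Let $A$ be a realization of $\cA$ in $L_p(\dom,w_\gamma;\C^N)$ with
\[
D(A)\subset W^m_p(\dom,w_\gamma;\C^N).
\]
If $A$ is invertible and sectorial, then $A$ has a bounded $H^\infty$-calculus and $\omega_{H^\infty}(A)=\omega(A)$.
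\end{thm}

Only one exponent $p$ is involved, there is no $R$-boundedness assumption, and the boundary conditions are not specified. Two consequences are immediate.

\begin{cor}\label{cor:LS}
Part \textup{(b)} of Theorem~\ref{thm:known} holds without the H\"older continuity.
\end{cor}

\begin{cor}\label{cor:equiv}
Let $\dom$, $p$, $\gamma$ and $\cA$ be as in Theorem~\ref{thm:intro} and let $A$ be a realization with $D(A)\subset W^m_p(\dom,w_\gamma;\C^N)$. The following are equivalent:
\begin{enumerate}[(i)]
\item $-A$ generates an exponentially stable analytic semigroup;
\item $A$ has $L_q(\R_+)$-maximal regularity for some, or all, $q\in(1,\infty)$;
\item $A$ is invertible and has a bounded $H^\infty$-calculus of angle less than $\pi/2$.
\end{enumerate}
In this case $D(A^\theta)=[X,D(A)]_\theta$ for all $\theta\in(0,1)$.
\end{cor}

So Brezis' question has a positive answer for this class of operators, for all $p$, $d$ and $m$. By (ii)$\Rightarrow$(iii), every theorem on maximal regularity in $W^m_p$ with time-independent coefficients, such as those in \cite{KK,DK,DG}, now comes with an $H^\infty$-calculus. The resolvent estimate remains a hypothesis, as it must, since it can fail for measurable elliptic coefficients. We treat finite systems in weighted Lebesgue spaces. The operator-valued coefficients of \cite{DDHPV} and the general Triebel--Lizorkin spaces of \cite{Lin} are not covered.

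The proof has three parts. First, $D(A)$ is not concentrated near $\partial\dom$, and a hole-filling argument in the spirit of \cite{Wid} shows that $D(A^*)$ is not either. This removes the boundary conditions from the problem. Second, in the interior both the inputs and the outputs of the resolvent can be smoothed, with errors that factor through one fixed bounded operator. These errors can be absorbed, which gives $R$-bounds for every $p$ and reduces the square functions to their local averages. Third, the averaged square functions are estimated by a local $Tb$ argument. The stopping time and sector decomposition used there are those from the solution of the Kato problem \cite{AHLMT,AKM}, which were first used in $L_p$ in \cite{HMP1}. The passage from square functions to the calculus follows \cite{CDMY,KW}.

\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects preliminaries and Section~\ref{sec:Tb} contains the $Tb$ theorem. The main result is proved in Section~\ref{sec:calc} and applied to parabolic problems in Section~\ref{sec:MR}.

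\textbf{Notations and conventions.} Scalars are complex, and the target $\C^N$ is usually suppressed. Functions on $\dom$ are extended by zero. Constants $C$, $c>0$ and those implicit in $\lesssim$ depend only on the constants in the hypotheses. Dependence on a further parameter $\varepsilon$ is shown by a subscript.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weights and function spaces}
For an open set $\dom\subset\R^d$ put
\[
\rho(x):=\min\{1,\dist(x,\R^d\setminus\dom)\}.
\]
This function is $1$-Lipschitz. A weight $w$ on $\dom$ is \emph{admissible} if $w(x)\eqsim w(y)$ whenever $|x-y|\le\rho(x)/2$. Every $w_\gamma$ is admissible. The space $W^m_p(\dom,w)$ consists of all $u$ with $\partial^\alpha u\in L_p(\dom,w)$ for $|\alpha|\le m$. A \emph{Lipschitz domain} is the region above a Lipschitz graph, or a domain with compact boundary that is locally of this form.

\subsection{The $H^\infty$-calculus and $L_q$-maximal regularity}\label{ss:calc}
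We refer to \cite{HNVW2,HNVW3}. Let $\Sigma_\sigma=\{z\neq0:|\arg z|<\sigma\}$. An invertible, densely defined operator $A$ is \emph{sectorial} if, for some $\sigma\in(0,\pi)$,
\begin{equation}\label{eq:sect}
\sup\{(1+|\lambda|)\norm{(\lambda+A)^{-1}}:|\arg\lambda|\le\pi-\sigma\}<\infty .
\end{equation}
The infimum of these $\sigma$ is $\omega(A)$. Let $\omega(A)<\sigma<\sigma'$ and let $H^\infty_0(\Sigma_{\sigma'})$ be the space of bounded holomorphic functions with polynomial decay at $0$ and $\infty$. For $\varphi$ in this space, $\varphi(A)=\frac1{2\pi i}\int_{\partial\Sigma_\sigma}\varphi(z)(z-A)^{-1}dz$. The \emph{$H^\infty(\Sigma_{\sigma'})$-calculus is bounded} if $\norm{\varphi(A)}\lesssim\norm{\varphi}_\infty$ for all such $\varphi$. The infimum of these $\sigma'$ is $\omega_{H^\infty}(A)$.

We say that $A$ has \emph{$L_q(\R_+)$-maximal regularity} if $\partial_t+A$ maps the functions in $W^1_q(\R_+;X)\cap L_q(\R_+;D(A))$ that vanish at $0$ bijectively onto $L_q(\R_+;X)$. We use two known facts for $X=L_p(\dom,w)$.
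\begin{itemize}
\item Maximal regularity implies that $-A$ generates an exponentially stable analytic semigroup \cite{Dore}.
\item Let $A$ be invertible with $\omega_{H^\infty}(A)<\pi/2$, and let $q\in(1,\infty)$. Then $A$ has $L_q(\R_+)$-maximal regularity, and $\partial_t+A$ is invertible on $L_q(\R,v;X)$ with domain $W^1_q(\R,v;X)\cap L_q(\R,v;D(A))$ for every $v\in A_q(\R)$; see \cite[Section~2.2]{Lin}. Moreover, $D(A^\theta)=[X,D(A)]_\theta$ by \cite[Corollary~15.3.10]{HNVW3}.
\end{itemize}

\subsection{Square functions}
Put $t_k:=2^{-k}$. Let $\cD_k$ be the set of dyadic cubes of side length $\ell(Q)=t_k$. We write $x_Q$ for the centre of $Q$, $F_Q$ for the average of $F$ over $Q$, and $\E_kF=\sum_{Q\in\cD_k}F_Q\one_Q$. For $r\in(1,\infty)$, functions $f_k$ and numbers $\beta_Q$, set
\[
\sq{f_k}_r:=\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_r,\qquad
\sq{\beta_Q}_r:=\Big\|\Big(\sum_Q|\beta_Q|^2\one_Q\Big)^{1/2}\Big\|_r .
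\]
We freely use the duality between $\sq{\cdot}_r$ and $\sq{\cdot}_{r'}$ and two standard inequalities. The first is the Fefferman--Stein inequality $\sq{Mf_k}_r\lesssim\sq{f_k}_r$ for the Hardy--Littlewood maximal operator $M$. The second is the Marcinkiewicz--Zygmund inequality $\sq{Tf_k}_r\lesssim\norm{T}\,\sq{f_k}_r$ for a single bounded operator $T$ on $L_r$. We also note that, for $b_{Q'}\ge0$ and $Q\in\cD_k$,
\begin{equation}\label{eq:expmax}
\sum_{Q'\in\cD_k}e^{-c\dist(Q,Q')/t_k}\,b_{Q'}\lesssim\inf_QM\Big(\sum_{Q'\in\cD_k}b_{Q'}\one_{Q'}\Big).
\end{equation}

Fix a real even $P\in C_c^\infty(B(0,1))$ with $\int P=1$ and $\int y^\alpha P=0$ for $1\le|\alpha|\le m$. Write $\kappa_t=t^{-d}\kappa(\cdot/t)$ for dilates of a function $\kappa$, and let $P_t$ also denote convolution with $P_t$. Taylor's formula gives, for $u\in W^m_{r,\mathrm{loc}}$,
\begin{equation}\label{eq:taylor}
u-P_tu=t^mK_t\nabla^mu,\qquad K_tF:=\int_0^1(1-s)^{m-1}\kappa_{st}*F\,ds .
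\end{equation}
Here the entries of $\kappa$ are multiples of $y^\alpha P$ with $|\alpha|=m$, so they have mean zero. Clearly $|K_tF|\lesssim MF$, and $K_tF(x)$ only involves $F$ on $B(x,t)$.

\begin{lemma}\label{lem:LP}
For $Q\in\cD_k$ let $\beta_Q(F):=|P_{t_k}F(x_Q)-F_Q|+t_k\sup_Q|\nabla P_{t_k}F|$. Then
\[
\sq{\beta_Q(F)}_r+\sq{K_{t_k}F}_r+\sq{K_{t_k}^*F}_r\lesssim\norm{F}_r .
\]
\end{lemma}

\begin{proof}
Let $\tilde\beta_Q$ be the supremum of $|\int Fh|$ over all $h$ supported in $3Q$ with $\int h=0$, $|h|\le|Q|^{-1}$ and $\norm{h(\cdot+y)-h}_1\le|y|/\ell(Q)$ for all $y$. Then $\beta_Q(F)\lesssim\tilde\beta_Q$. Also $|\kappa_\tau*F|\lesssim\tilde\beta_Q$ on $Q$ if $\ell(Q)/2<\tau\le\ell(Q)$, and likewise for the reflected kernel. By Minkowski's inequality in $s$, it suffices to bound $\sq{\tilde\beta_Q}_r$.

By Calder\'on's formula, $F=\sum_j\phi_{t_j}*F_j$ with an even $\phi\in C_c^\infty$ of mean zero and $\sq{F_j}_r\lesssim\norm{F}_r$. Let $h$ be as above and $Q\in\cD_k$. For $j\le k$, the function $\phi_{t_j}*h$ is supported in $B(x_Q,Ct_j)$ and bounded by $C2^{j-k}t_j^{-d}$. For $j>k$, it is supported in $CQ$, bounded by $C|Q|^{-1}$, and has $L_1$-norm at most $C2^{k-j}$. So for $1<s<\min\{r,2\}$,
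\[
\tilde\beta_Q\lesssim\sum_j2^{-|j-k|/s'}\inf_Q(M|F_j|^s)^{1/s}.
\]
The Fefferman--Stein inequality in $L_{r/s}(\ell_{2/s})$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:Carleson}
Let $\alpha_Q\ge0$ be indexed by the dyadic subcubes of a dyadic cube $S$. Suppose that for each dyadic $Q_0\subset S$ we have $\sum_{Q\subset Q_0}\alpha_Q^2\one_Q\le C_1$ on a subset of $Q_0$ of measure at least $\eta|Q_0|$. Then $\sq{\alpha_QF_Q}_r\lesssim\norm{F}_r$.
\end{lemma}

\begin{proof}
The maximal cubes $Q'\subset Q_0$ with $\sum_{Q'\subset Q\subset Q_0}\alpha_Q^2>C_1$ have total measure at most $(1-\eta)|Q_0|$. The cubes not contained in any of them contribute at most $C_1|Q_0|$ to $\sum_{Q\subset Q_0}\alpha_Q^2|Q|$. By iteration this sum is at most $C_1|Q_0|/\eta$. So the $\alpha_Q|Q|^{1/2}$ are Haar coefficients of a dyadic BMO function. The assertion is the $L_r$-boundedness of the dyadic paraproduct with this symbol, expressed through the Haar square function; see \cite{Per}.
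\end{proof}

\section{A $Tb$ Theorem}\label{sec:Tb}

Fix a dyadic cube $S$ of side length $\ell$, and let $k$ range over the integers with $t_k\le\ell$. Let $r\in(1,\infty)$ and $n\in\{0,m\}$. Let $\cV$ be the space of $v\in W^n_r(\R^d;\C^N)$ that vanish outside $5S$, and put
\[
Jv:=(\ell^{|\alpha|-n}\partial^\alpha v)_{|\alpha|\le n},
\]
a function with values in some $\C^{N'}$. Vectors $\xi\in\C^{N'}$ are identified with constant functions.

\begin{thm}\label{thm:Tb}
Let $\Theta_k:L_r(7S;\C^{N'})\to L_r(S;\C^N)$ be linear operators with the following properties.
\begin{itemize}
\item[(T1)] $\norm{\one_Q\Theta_k\one_{Q'}}\lesssim e^{-c\dist(Q,Q')/t_k}$ for $Q,Q'\in\cD_k$.
\item[(T2)] $\sq{\Theta_kJ(v-P_{t_k}v)}_r\lesssim\norm{Jv}_r$ for $v\in\cV$.
\item[(T3)] For every dyadic $Q_0\subset S$ and every unit vector $\xi\in\C^{N'}$ there is $v\in\cV$ with $|(Jv)_{Q_0}|\le\frac14$ and
\[
\norm{Jv}_r+\sum_{t_k\le\ell(Q_0)}\norm{\Theta_k(\xi+Jv)}_{L_r(Q_0)}\lesssim|Q_0|^{1/r}.
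\]
\end{itemize}
Then $\sq{\E_k|\Theta_kJv|}_r\lesssim\norm{Jv}_r$ for all $v\in\cV$.
\end{thm}

The proof rests on a principal part approximation.

\begin{lemma}\label{lem:pp}
For $v\in\cV$, $F=Jv$ and $Q\in\cD_k$ with $Q\subset S$, let $e_Q(F)$ be the average of $|\Theta_k(F-F_Q)|$ over $Q$. Then $\sq{e_Q(F)}_r\lesssim\norm{F}_r$.
\end{lemma}

\begin{proof}
Write $F-F_Q=(F-P_{t_k}F)+(P_{t_k}F-F_Q)$. The first term is covered by (T2) and the Fefferman--Stein inequality. For the second, (T1) and H\"older's inequality give
\begin{equation}\label{eq:bddinput}
|\Theta_kG|_Q\lesssim\sum_{Q'\in\cD_k}e^{-c\dist(Q,Q')/t_k}\norm{G}_{L_\infty(Q')},
\end{equation}
where $|\Theta_kG|_Q$ is the average of $|\Theta_kG|$ over $Q$. Take $G=P_{t_k}F-F_Q$. Integrating $\nabla P_{t_k}F$ along segments from $x_Q$, we bound $\norm{G}_{L_\infty(Q')}$ by $C\sum\beta_{Q''}(F)$, where the sum is over $Q''\in\cD_k$ with $\dist(Q,Q'')\le\dist(Q,Q')+Ct_k$. Hence $|\Theta_kG|_Q\lesssim\sum_{Q''}e^{-c\dist(Q,Q'')/t_k}\beta_{Q''}(F)$ with a smaller $c$. Now apply \eqref{eq:expmax} and Lemma~\ref{lem:LP}.
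\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tb}]
For $Q\in\cD_k$ with $Q\subset S$, consider the seminorm $N_Q(\zeta):=|\Theta_k\zeta|_Q$ on $\C^{N'}$, and let $\alpha_Q:=\max_{|\zeta|=1}N_Q(\zeta)$. Since $|\Theta_kF|_Q\le e_Q(F)+\alpha_Q|F_Q|$, it suffices to prove $\sq{\alpha_QF_Q}_r\lesssim\norm{F}_r$. By the Hahn--Banach theorem there are unit vectors $\xi_Q$ with
\[
N_Q(\zeta)\ge\alpha_Q|\ip{\zeta,\xi_Q}|,\qquad\zeta\in\C^{N'}.
\]

Fix a unit vector $\xi$ and a dyadic cube $Q_0\subset S$. Let $v$ be given by (T3) and put $b=\xi+Jv$. Then $\operatorname{Re}\ip{b_{Q_0},\xi}\ge\frac34$ and $\norm{b}_{L_r(Q_0)}\le C_0|Q_0|^{1/r}$. Select the maximal dyadic cubes $Q\subset Q_0$ with $|b_Q|>\Lambda$ or $\operatorname{Re}\ip{b_Q,\xi}<\frac12$. Let $Z$ be the part of $Q_0$ that they leave uncovered, and let $Y$ be the union of those with $|b_Q|>\Lambda$. Then $|Y|\le(C_0/\Lambda)^r|Q_0|$ and
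\[
\tfrac34|Q_0|\le\tfrac12|Q_0|+\int_{Y\cup Z}|b|\le\tfrac12|Q_0|+C_0|Q_0|^{1/r}(|Y|+|Z|)^{1/r'}.
\]
So we can fix $\Lambda$ and $\eta>0$, depending only on $C_0$ and $r$, such that $|Z|\ge2\eta|Q_0|$.

Let $\cD(\xi)$ be the set of cubes with $|\xi_Q-\xi|\le1/(4\Lambda)$. If $Q\in\cD(\xi)\cap\cD_k$ is contained in $Q_0$ and meets $Z$, then $|\ip{b_Q,\xi_Q}|\ge\frac14$, and so
\[
\tfrac14\alpha_Q\le N_Q(b_Q)\le|\Theta_kb|_Q+e_Q(Jv).
\]
By (T3) and Lemma~\ref{lem:pp}, the right-hand side, restricted to $Q\subset Q_0$, has $\sq{\cdot}_r$-norm at most $C|Q_0|^{1/r}$. By Chebyshev's inequality, $\sum_{Q\in\cD(\xi),\,Q\subset Q_0}\alpha_Q^2\one_Q\le C_1$ on a subset of $Z$ of measure at least $\eta|Q_0|$. Thus Lemma~\ref{lem:Carleson} applies to the $\alpha_Q$ with $Q\in\cD(\xi)$. By compactness of the unit sphere, a bounded number of sets $\cD(\xi)$ contain all cubes.
\end{proof}

\section{The $H^\infty$-calculus}\label{sec:calc}

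\subsection{Assumptions on the Differential Operator}
Let $\dom\subset\R^d$ be any nonempty open set, $w$ an admissible weight and $p\in(1,\infty)$. Let $A$ be a realization of $\cA=\sum_{|\alpha|\le m}a_\alpha\partial^\alpha$ in $X=L_p(\dom,w;\C^N)$. We impose one condition each on the coefficients, the interior and the boundary.
\begin{itemize}
\item[(C)] $\rho^{m-|\alpha|}a_\alpha\in L_\infty(\dom;\C^{N\times N})$ for $|\alpha|\le m$.
\item[(I)] For $u\in D(A)$ and $0<t\le1$,
\[
\sum_{j=0}^mt^j\norm{\one_{\{\rho\ge t\}}\nabla^ju}_X\lesssim\norm{u}_X+t^m\norm{Au}_X.
\]
\item[(B)] There is $\vartheta>0$ such that, for $u\in D(A)$ and $0<\tau\le t\le1$,
\[
\norm{\one_{\{\rho\le\tau\}}u}_X\lesssim(\tau/t)^\vartheta\big(\norm{u}_X+t^m\norm{Au}_X\big).
\]
\end{itemize}

\begin{ex}\label{ex:Lip}
These conditions hold in the setting of Theorem~\ref{thm:intro}. Condition (C) is clear. The closed graph theorem gives $\norm{\nabla^mu}_X\lesssim\norm{u}_X+\norm{Au}_X$. Then (I) follows from the interpolation inequality for intermediate derivatives on cubes of side length $ct$ that meet $\{\rho\ge t\}$, since $w_\gamma$ is comparable to a constant on each of them.

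Condition (B) is trivial for $\dom=\R^d$. For a Lipschitz domain fix $0<\vartheta<\min\{1,\frac{1+\gamma}p\}$. For a function $u$ on $(0,1)$, Taylor's formula at $1$ and H\"older's inequality give
\[
|u(y)|\lesssim\norm{u}_{W^m_p(\frac12,1)}+\int_y^1|u^{(m)}|\lesssim y^{\vartheta-\frac{1+\gamma}p}\big(\norm{u}_{L_p((0,1),y^\gamma)}+\norm{u^{(m)}}_{L_p((0,1),y^\gamma)}\big).
\]
Integrating and rescaling, we get
\[
\norm{u}_{L_p((0,\tau),y^\gamma)}\lesssim(\tau/t)^\vartheta\big(\norm{u}_{L_p((0,t),y^\gamma)}+t^m\norm{u^{(m)}}_{L_p((0,t),y^\gamma)}\big).
\]
In a boundary chart, the height $y$ above the graph is comparable to the distance to $\partial\dom$. Applying the last inequality on vertical lines gives (B) for $t\le t_0$, where $t_0$ depends on the charts. The case $t_0<t\le1$ follows by increasing the constant.
\end{ex}

\begin{thm}\label{thm:main}
Let $A$ be an invertible sectorial realization of $\cA$ satisfying \textup{(C)}, \textup{(I)} and \textup{(B)}. Let $\omega(A)<\sigma<\sigma'<\pi$. Then
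\[
\norm{\varphi(A)}\le C\norm{\varphi}_\infty,\qquad\varphi\in H^\infty_0(\Sigma_{\sigma'}).
\]
The constant depends only on $d$, $N$, $m$, $p$, $\sigma$, $\sigma'$, the admissibility constant of $w$, and the constants in \textup{(C)}, \textup{(I)}, \textup{(B)} and \eqref{eq:sect}.
\end{thm}

By Example~\ref{ex:Lip}, this implies Theorem~\ref{thm:intro}. The proof occupies the rest of this section.

A partition of unity on Whitney cubes gives a smooth function $\varpi\eqsim w^{1/p}$ with $|\nabla^j\varpi|\lesssim\rho^{-j}\varpi$ for $j\le m$. The operator $\varpi A\varpi^{-1}$ in $L_p(\dom)$ again satisfies the hypotheses. \emph{So we assume from now on that $w=1$.}

If $v\in W^m_p(\R^d)$ vanishes on $\{\rho<\tau\}$ for some $\tau>0$, then $v\in D(A)$. Indeed, $v$ is a limit in $W^m_p$ of test functions supported in $\{\rho>\tau/2\}$, and $A$ is closed.

Let $\nu\in\C$ with $|\arg\nu|\le\pi-\sigma$ and $1\le|\nu|\le2^m$. All estimates are uniform in $\nu$. We write
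\[
R(t):=\lambda(\lambda+A)^{-1}\ \text{ with }\lambda=\nu t^{-m},\qquad R_k:=R(t_k),
\]
so that $t^mAR(t)=\nu(1-R(t))$. Further, $U(t)$ denotes a fixed polynomial in $R(t)$ without constant term, and $U_k:=U(t_k)$.

\subsection{Localization}
Consider the layers $L_i:=\{t_{i+1}<\rho\le t_i\}$ for $i\ge0$, and let $L_i=\emptyset$ for $i<0$. Fix $n_0$ with $2^{n_0}\ge100\sqrt d$. Let $\cW_i$ be the set of $S\in\cD_{i+n_0}$ that meet $L_i$, and put $S^\circ:=S\cap L_i$ and $\cW:=\bigcup_i\cW_i$. For $S\in\cW_i$ we have $15S\subset L_{i-1}\cup L_i\cup L_{i+1}$, and $\rho\ge\ell(S)$ on $15S$. The sets $S^\circ$ are disjoint and the cubes $3S$ have bounded overlap.

\begin{prop}\label{prop:loc}
For $k\in\Z$ we have
\[
U_k=B_k+\sum_{S\in\cW,\ \ell(S)\ge t_k}\one_{S^\circ}U_k\one_{3S},
\]
where $\sq{B_kf_k}_p\lesssim\norm{\sup_k|f_k|}_p$ and $\sq{B_k^*h_k}_{p'}\lesssim\norm{\sup_k|h_k|}_{p'}$.
\end{prop}

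We need two lemmas. The first is an off-diagonal estimate, proved by the usual exponential conjugation.

\begin{lemma}\label{lem:OD}
Let $0<t\le1$ and $s>0$. If $\rho\ge s$ on $E$ and $\dist(E,F)\ge s$, then
\[
\norm{\one_EU(t)\one_F}+\norm{\one_FU(t)\one_E}\lesssim e^{-cs/t}.
\]
\end{lemma}

\begin{proof}
We may assume $s\ge2t$. Choose a smooth $\theta$ with $\theta=1$ on $E$, $\theta=0$ outside the $s/2$-neighbourhood of $E$, and $|\nabla^j\theta|\lesssim s^{-j}$ for $j\le m$. For $0<\varepsilon<1$, the function $\phi=\pm\varepsilon(s/t)\theta$ vanishes on $\{\rho<t\}$, and $|\nabla^j\phi|\lesssim\varepsilon t^{-j}$ for $1\le j\le m$. If $u\in D(A)$, then $(e^{\pm\phi}-1)u\in W^m_p(\R^d)$ by (I). So $e^\phi D(A)=D(A)$. By (C),
\[
e^\phi Ae^{-\phi}=A+T,\qquad T=\sum_{|\beta|<m}b_\beta\partial^\beta,\qquad|b_\beta|\lesssim\varepsilon t^{|\beta|-m}\one_{\{\rho\ge t\}}.
\]
By (I), $\norm{T(\lambda+A)^{-1}}\lesssim\varepsilon$ for $\lambda=\nu t^{-m}$. For a fixed small $\varepsilon$, a Neumann series gives $\norm{e^\phi R(t)e^{-\phi}}\lesssim1$. Hence $\norm{e^\phi U(t)e^{-\phi}}\lesssim1$, and the two signs give the two estimates.
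\end{proof}

The second lemma transfers (B) to the adjoint, about whose domain nothing has been assumed.

\begin{lemma}\label{lem:hole}
There is $\vartheta'>0$ such that, for $0<t\le1$ and $\tau>0$,
\[
\norm{\one_{\{\rho\le\tau\}}U(t)}+\norm{U(t)\one_{\{\rho\le\tau\}}}\lesssim(\tau/t)^{\vartheta'}.
\]
\end{lemma}

\begin{proof}
The first term is bounded by (B). For the second it suffices, by duality, to take $z\in D(A^*)$ with $\norm{z}_{p'}+t^m\norm{A^*z}_{p'}\le1$ and to prove $n(\tau):=\norm{\one_{\{\rho\le\tau\}}z}_{p'}\lesssim(\tau/t)^{\vartheta'}$.

Let $\Lambda\ge2$ and suppose $s:=\Lambda\tau\le t$. Let $g$ be supported in $\{\rho\le\tau\}$ with $\norm{g}_p=1$, and put $u=(1+s^mA)^{-1}g$. By (B), $\norm{\one_{\{\rho\le\tau\}}u}_p\lesssim\Lambda^{-\vartheta}$. Applying Lemma~\ref{lem:OD} on the sets $\{2^js<\rho\le2^{j+1}s\}$, $j\ge1$, we also get $\norm{\rho u}_p\lesssim s$. Since $\ip{g,z}=\ip{u,z}+s^m\ip{u,A^*z}$, taking the supremum over $g$ yields
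\[
n(\tau)\le C\Lambda^{-\vartheta}n(\tau)+C\Lambda\norm{(\tau/\rho)\one_{\{\rho>\tau\}}z}_{p'}+C(\Lambda\tau/t)^m .
\]
Fix $\Lambda$ so large that the first term can be absorbed. As $n(\tau)\le1$, we obtain for all $\tau>0$
\[
\int_{\{\rho\le\tau\}}|z|^{p'}\le C\int_{\{\rho>\tau\}}(\tau/\rho)^{p'}|z|^{p'}+C\min\{1,\tau/t\}^{p'}.
\]
Multiply by $\tau^{-1-\varepsilon}$, where $0<\varepsilon<1$, and integrate over $\tau>\tau_0$. This gives
\[
\frac1\varepsilon\int\max\{\rho,\tau_0\}^{-\varepsilon}|z|^{p'}\le\frac C{p'-\varepsilon}\int\max\{\rho,\tau_0\}^{-\varepsilon}|z|^{p'}+C_\varepsilon t^{-\varepsilon}.
\]
Fix $\varepsilon$ small, absorb, and let $\tau_0\to0$. Then $\int\rho^{-\varepsilon}|z|^{p'}\lesssim t^{-\varepsilon}$, which proves the claim with $\vartheta'=\varepsilon/p'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
For $k<0$ we have $B_k=U_k$, and $\norm{U_k}\lesssim2^{km}$ by \eqref{eq:sect}. These norms are summable. For $k\ge0$ we claim that
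\begin{equation}\label{eq:block}
\norm{\one_{L_i}B_k\one_{L_j}}\lesssim2^{-\vartheta'\max\{|i-k|,|j-k|\}}.
\end{equation}

If $|i-j|\ge2$, we may replace $B_k$ by $U_k$ in \eqref{eq:block}. Lemma~\ref{lem:hole} gives the bound $2^{-\vartheta'(\max\{i,j\}-k)}$, and Lemma~\ref{lem:OD} gives the bound $\exp(-c2^{k-\min\{i,j\}})$. One of the two implies \eqref{eq:block}. If $|i-j|\le1$ and $i>k-n_0$, we may again replace $B_k$ by $U_k$, and Lemma~\ref{lem:hole} suffices.

Let $|i-j|\le1$ and $i\le k-n_0$. Then $\one_{L_i}B_k=\sum_S\one_{S\cap L_i}U_k\one_{\R^d\setminus3S}$, summed over $S\in\cD_{i+n_0}$. Split $\cD_{i+n_0}$ into $3^d$ classes, in each of which the cubes $3S$ tile $\R^d$. In a given class, select each cube independently with probability $\frac12$. Let $E$ be the union of the sets $S\cap L_i$ over the selected cubes, and $F$ the union of the cubes $3S$ over the others. The part of the sum belonging to this class is four times the expectation of $\one_EU_k\one_F$, as one sees by testing against compactly supported functions. Lemma~\ref{lem:OD} with $s=t_{i+n_0}$ bounds its norm by $C\exp(-c2^{k-i})$. This proves \eqref{eq:block}.

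Fix $a,b\in\Z$. As $k$ varies, the layers $L_{k+a}$ are disjoint, and so are the layers $L_{k+b}$. Therefore, for $k\ge0$,
\[
\sq{\one_{L_{k+a}}B_k\one_{L_{k+b}}f_k}_p^p=\sum_k\norm{\one_{L_{k+a}}B_k\one_{L_{k+b}}f_k}_p^p\lesssim2^{-p\vartheta'\max\{|a|,|b|\}}\,\norm{\sup_k|f_k|}_p^p .
\]
Take $p$-th roots and sum over $a$ and $b$. The proof for $B_k^*$ is the same.
\end{proof}

Proposition~\ref{prop:loc} will be used in the following form. Let $\omega_k\in[0,1]$ and consider any one of the maps
\[
(f_k)\mapsto(\omega_kU_kf_k),\qquad f\mapsto(\omega_kU_kf),\qquad h\mapsto(\omega_kU_k^*h),
\]
with the norm $\sq{\cdot}_p$, respectively $\sq{\cdot}_{p'}$, on sequences. Its \emph{localization to $S$} is the map obtained by replacing $U_k$ with $\one_SU_k$, hence $U_k^*$ with $U_k^*\one_S$, and keeping only the $k$ with $t_k\le\ell(S)$. Then
\begin{equation}\label{eq:locprinciple}
\text{norm of the map}\ \lesssim\ 1+\sup_{S\in\cW}\ \text{norm of its localization to }S.
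\end{equation}
Indeed, the sets $S^\circ$ are disjoint and the cubes $3S$ have bounded overlap, so the $p$-th (or $p'$-th) powers of the local estimates can be summed.

\subsection{Smoothing and $R$-bounds}
Call a dyadic cube $S$ \emph{interior} if $\rho\ge\ell(S)$ on $9S$. If $S\in\cW$, then every dyadic cube in $7S$ of the same size as $S$ is interior. Whenever an interior cube $S$ is fixed, we write $\ell=\ell(S)$ and let $k$ range over $t_k\le\ell$.

Let $J$ and $\cV$ be as in Section~\ref{sec:Tb}, with $n=m$ and $r=p$. By (C), there is a matrix function $a$ with $|a|\lesssim1$ and
\[
(\ell^{-m}+\cA)v=aJv\quad\text{on }9S.
\]
By (I), the operator
\begin{equation}\label{eq:single}
\one_{9S}J(\ell^{-m}+A)^{-1}\quad\text{has norm at most $C$ on }L_p.
\end{equation}
It does not depend on $k$, so the Marcinkiewicz--Zygmund inequality applies to it. This is the source of the next lemma.

Fix $\chi\in C_c^\infty(5S)$ with $\chi=1$ on $3S$ and $|\nabla^j\chi|\lesssim\ell^{-j}$, and put $Vf:=\chi(\ell^{-m}+A)^{-1}f$. Then
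\begin{equation}\label{eq:V}
Vf\in\cV,\qquad\norm{JVf}_p\lesssim\norm{f}_p,\qquad f=aJVf\ \text{ on }3S.
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $S$ be an interior cube and $0<\varepsilon<1$.
\begin{enumerate}[(a)]
\item For $u_k\in D(A)$ we have $\sq{t_k^m\one_{9S}\nabla^mu_k}_p\lesssim\sq{u_k}_p+\sq{t_k^mAu_k}_p$ and
\[
\sq{\one_Su_k}_p\le C_\varepsilon\sq{\one_{3S}\E_k|u_k|}_p+C\varepsilon\big(\sq{u_k}_p+\sq{t_k^mAu_k}_p\big).
\]
\item Every sequence $(f_k)$ can be written as $f_k=g_k+(\ell^{-m}+A)y_k+e_k$. Here $g_k$ vanishes outside $7S$, $y_k\in D(A)$, $e_k$ vanishes on $3S$, $\norm{e_k}_p\lesssim\norm{f_k}_p$, and
\[
\sq{g_k}_p\lesssim\sq{f_k}_p,\qquad\sq{g_k^\sharp}_p\le C_\varepsilon\sq{f_k}_p,\qquad\sq{t_k^{-m}y_k}_p\lesssim\varepsilon\sq{f_k}_p,
\]
where $g_k^\sharp:=\sum_{Q\in\cD_k}\norm{g_k}_{L_\infty(Q)}\one_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first estimate follows by applying \eqref{eq:single} to the sequence $t_k^m(\ell^{-m}+A)u_k$. By \eqref{eq:taylor}, on $S$ we have
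\[
|u_k|\le|P_{\varepsilon t_k}u_k|+C\varepsilon^mM(t_k^m\one_{3S}\nabla^mu_k),\qquad|P_{\varepsilon t_k}u_k|\le C_\varepsilon M(\one_{3S}\E_k|u_k|).
\]
This gives the second estimate.

(b) Let $v_k=Vf_k$, so that $\sq{Jv_k}_p\lesssim\sq{f_k}_p$. Put
\[
g_k=aP_{\varepsilon t_k}Jv_k,\qquad y_k=v_k-P_{\varepsilon t_k}v_k,\qquad e_k=f_k-aJv_k .
\]
Then $|g_k|\lesssim M(Jv_k)$ and $g_k^\sharp\le C_\varepsilon M(Jv_k)$. By \eqref{eq:taylor}, $t_k^{-m}|y_k|\lesssim\varepsilon^mM(Jv_k)$. The assertions about $e_k$ follow from \eqref{eq:V}.
\end{proof}

\begin{prop}\label{prop:R}
We have $\sq{R_kf_k}_p\lesssim\sq{f_k}_p$, where $k$ ranges over $\Z$.
\end{prop}

\begin{proof}
Let $\mathcal R$ be the best constant for sequences supported in a fixed finite set of indices. It is finite. Fix $S\in\cW$, take $\sq{f_k}_p\le1$, and decompose $f_k$ by Lemma~\ref{lem:smooth}(b).

By Lemma~\ref{lem:OD}, $\sum_k\norm{\one_SR_ke_k}_p\lesssim\sum_ke^{-c\ell/t_k}\lesssim1$. Next,
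\[
R_k(\ell^{-m}+A)y_k=\big((t_k/\ell)^mR_k+\nu(1-R_k)\big)t_k^{-m}y_k,
\]
and this sequence has norm at most $C\varepsilon(1+\mathcal R)$.

Finally, apply Lemma~\ref{lem:smooth}(a) to $u_k=R_kg_k$. We have $\sq{u_k}_p+\sq{t_k^mAu_k}_p\lesssim1+\mathcal R$. Distances within $7S$ are at most $C\ell$, so Lemma~\ref{lem:OD} gives (T1) for $R_k$ and cubes in $7S$. By \eqref{eq:bddinput} and \eqref{eq:expmax}, $\one_{3S}\E_k|u_k|\lesssim Mg_k^\sharp$. Hence $\sq{\one_Su_k}_p\le C_\varepsilon+C\varepsilon\mathcal R$.

Altogether, \eqref{eq:locprinciple} gives $\mathcal R\le C_\varepsilon+C\varepsilon\mathcal R$. Choosing $\varepsilon$ small bounds $\mathcal R$ independently of the index set.
\end{proof}

For $z\in\partial\Sigma_\sigma\setminus\{0\}$, the sequence $z(z-t_k^mA)^{-1}$ is a shift of a sequence $(R_k)$ for a suitable $\nu$. So for $\varphi_k\in H^\infty_0(\Sigma_{\sigma'})$ the Cauchy integral gives
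\begin{equation}\label{eq:diagcalc}
\sq{\varphi_k(t_k^mA)f_k}_p\lesssim\int_{\partial\Sigma_\sigma}\sup_k|\varphi_k(z)|\,\frac{|dz|}{|z|}\;\sq{f_k}_p .
\end{equation}
By duality the same bound holds for the adjoint operators in $\sq{\cdot}_{p'}$.

\subsection{Square Function Estimates}
From now on $\nu=1$. Let $\psi(z)=z(1+z)^{-3}$ and $\tilde\psi(z)=z\psi(z)$, and put
\[
\psi_k:=\psi(t_k^mA)=R_k^2-R_k^3,\qquad\tilde\psi_k:=\tilde\psi(t_k^mA)=t_k^mA\psi_k .
\]
The results on $U_k$ apply to $\psi_k$. We first estimate the averaged square functions.

\begin{prop}\label{prop:cone}
For every interior cube $S$,
\[
\sq{\one_S\E_k|\psi_kf|}_p\lesssim\norm{f}_p,\qquad\sq{\one_S\E_k|\psi_k^*h|}_{p'}\lesssim\norm{h}_{p'} .
\]
\end{prop}

\begin{proof}
We apply Theorem~\ref{thm:Tb} in two cases:
\begin{itemize}
\item[(1)] $r=p$, $n=m$ and $\Theta_kF=\one_S\psi_k(\one_{7S}aF)$;
\item[(2)] $r=p'$, $n=0$ and $\Theta_kF=\one_S\psi_k^*(\one_{7S}F)$.
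\end{itemize}
This suffices. Indeed, by \eqref{eq:V} and Lemma~\ref{lem:OD}, the differences $\one_S\psi_kf-\Theta_kJVf$ in case (1) and $\one_S\psi_k^*h-\Theta_k(\one_{5S}h)$ in case (2) have norms at most $Ce^{-c\ell/t_k}\norm{f}_p$ and $Ce^{-c\ell/t_k}\norm{h}_{p'}$, and these are summable. In both cases (T1) follows from Lemma~\ref{lem:OD}.

\emph{Condition \textup{(T2)}.} In case (1) we have $v-P_{t_k}v\in D(A)$, and \eqref{eq:taylor} gives
\[
\Theta_kJ(v-P_{t_k}v)=\one_S\big((t_k/\ell)^m\psi_k+\tilde\psi_k\big)K_{t_k}\nabla^mv .
\]
Now use \eqref{eq:diagcalc} and Lemma~\ref{lem:LP}. In case (2), let $f_k\in L_p(S)$ and $u_k=\psi_kf_k$. Since $v$ vanishes outside $5S$,
\[
\ip{f_k,\Theta_k(v-P_{t_k}v)}=\ip{u_k-P_{t_k}u_k,v}=\ip{t_k^m\one_{7S}\nabla^mu_k,K_{t_k}^*v}.
\]
By Lemma~\ref{lem:smooth}(a), \eqref{eq:diagcalc} and Lemma~\ref{lem:LP}, the sum over $k$ is bounded by $C\sq{f_k}_p\norm{v}_{p'}$.

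\emph{Condition \textup{(T3)}.} Fix $Q_0$ and $\xi$. Put $\ell_0=\ell(Q_0)$ and $s=\varepsilon\ell_0$, with $\varepsilon\in(0,1)$ to be chosen. Take $\theta\in C_c^\infty(Q_0)$ with $0\le\theta\le1$, $|Q_0\cap\{\theta\ne1\}|\lesssim\sqrt\varepsilon\,|Q_0|$ and $|\nabla^j\theta|\lesssim(\sqrt\varepsilon\,\ell_0)^{-j}$.

In case (1), let $G=\one_{7Q_0}a\xi$ and $u=-(s^{-m}+A)^{-1}G$. By (I),
\[
\norm{\nabla^ju}_{L_p(9S)}\lesssim s^{m-j}|Q_0|^{1/p},\qquad j\le m .
\]
Let $v=\chi_0u$, where $\chi_0\in C_c^\infty(5Q_0)$ equals $1$ on $3Q_0$ and $|\nabla^j\chi_0|\lesssim\ell_0^{-j}$. Then $\norm{Jv}_p\lesssim|Q_0|^{1/p}$. The components of $(Jv)_{Q_0}$ with $|\alpha|<m$ are $O(\varepsilon)$. For $|\alpha|=m$, H\"older's inequality shows that the average of $(1-\theta)\partial^\alpha u$ over $Q_0$ is $O(\varepsilon^{1/(2p')})$. One integration by parts shows that the average of $\theta\partial^\alpha u$ is $O(\sqrt\varepsilon)$. Moreover, on $3Q_0$ the function $Y:=\one_{7S}a(\xi+Jv)$ coincides with
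\[
y:=G+(\ell^{-m}+A)u=(\ell^{-m}-s^{-m})u\in D(A).
\]

In case (2), let $G=\one_{7Q_0}\xi$, $y=R(s)^*G\in D(A^*)$ and $v=\one_{3Q_0}(y-G)$. Then $\norm{v}_{p'}\lesssim|Q_0|^{1/p'}$, and $Y:=\one_{7S}(\xi+v)$ coincides with $y$ on $3Q_0$. For a unit vector $\zeta\in\C^N$ we have $\ip{\one_{Q_0}\zeta,v}=\ip{(R(s)-1)\one_{Q_0}\zeta,G}$. By (C),
\[
\norm{(R(s)-1)\one_{Q_0}\zeta}_p\lesssim\norm{\one_{Q_0}-\theta}_p+s^m\norm{\cA(\theta\zeta)}_p\lesssim(\varepsilon^{1/(2p)}+\varepsilon^{m/2})|Q_0|^{1/p}.
\]

So in both cases we can fix $\varepsilon$ such that $|(Jv)_{Q_0}|\le\frac14$. It remains to estimate $\Theta_k(\xi+Jv)$, which equals $\psi_kY$ on $Q_0$. Here and below $A$ and $\psi_k$ are replaced by their adjoints in case (2). We have $\norm{y}_r+\ell_0^m\norm{Ay}_r\lesssim|Q_0|^{1/r}$, and hence
\[
\norm{\psi_ky}_r\lesssim t_k^m\norm{Ay}_r\lesssim(t_k/\ell_0)^m|Q_0|^{1/r}.
\]
The difference $Y-y$ is the sum of two functions vanishing on $3Q_0$. One has $L_r$-norm at most $C|Q_0|^{1/r}$, and the other is bounded and supported in $7S$. Splitting the second one over dyadic annuli around $Q_0$, we get from Lemma~\ref{lem:OD} that
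\[
\norm{\psi_k(Y-y)}_{L_r(Q_0)}\lesssim\sum_{j\ge0}e^{-c2^j\ell_0/t_k}\,2^{jd/r}|Q_0|^{1/r}\lesssim(t_k/\ell_0)|Q_0|^{1/r}.
\]
Both bounds are summable over $t_k\le\ell_0$.
\end{proof}

To remove the averages we need a reproducing formula. Put
\[
\Phi(z):=1-\big(1-(1+z)^{-6}\big)^4,\qquad\zeta(z):=\frac{\Phi(z)-\Phi(2^mz)}{\psi(z)^2}.
\]
Then $|\zeta(z)|\lesssim\min\{|z|,|z|^{-1}\}^2$ on $\Sigma_{\sigma'}$. For $f\in X$, $\Phi(t_k^mA)f$ tends to $f$ as $k\to\infty$ and to $0$ as $k\to-\infty$. By telescoping,
\begin{equation}\label{eq:repro}
f=\sum_{k\in\Z}\zeta(t_k^mA)\psi_k^2f .
\end{equation}
Since $X$ is reflexive, the same formula holds for the adjoints.

\begin{prop}\label{prop:SF}
We have $\sq{\psi_kf}_p\lesssim\norm{f}_p$ and $\sq{\psi_k^*h}_{p'}\lesssim\norm{h}_{p'}$, where $k$ ranges over $\Z$.
\end{prop}

\begin{proof}
For $\epsilon_0>0$ let $\omega_k=(1+\epsilon_02^k)^{-1/2}$. Let $\mathcal S$ and $\mathcal S_*$ be the best constants in
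\[
\sq{\omega_k\psi_kf}_p\le\mathcal S\norm{f}_p,\qquad\sq{\omega_k\psi_k^*h}_{p'}\le\mathcal S_*\norm{h}_{p'}.
\]
They are finite, because $\sum_k\omega_k\norm{\psi_k}<\infty$. By \eqref{eq:repro},
\[
\tilde\psi_kf=\sum_{j\in\Z}\eta_j(t_k^mA)\psi_{k+j}f,\qquad\eta_j(z):=\tilde\psi(z)(\zeta\psi)(2^{-jm}z).
\]
We have $\int_{\partial\Sigma_\sigma}|\eta_j(z)|\,|dz|/|z|\lesssim2^{-|j|m}$ and $\omega_k\le2^{|j|/2}\omega_{k+j}$. So \eqref{eq:diagcalc} and its dual give
\begin{equation}\label{eq:tilde}
\sq{\omega_k\tilde\psi_kf}_p\lesssim\mathcal S\norm{f}_p,\qquad\sq{\omega_k\tilde\psi_k^*h}_{p'}\lesssim\mathcal S_*\norm{h}_{p'}.
\end{equation}

Fix $S\in\cW$ and restrict to $t_k\le\ell$. Apply Lemma~\ref{lem:smooth}(a) to $u_k=\omega_k\psi_kf$. Using \eqref{eq:tilde}, and Proposition~\ref{prop:cone} for the $3^d$ interior cubes that make up $3S$, we find
\[
\sq{\one_S\omega_k\psi_kf}_p\le(C_\varepsilon+C\varepsilon\mathcal S)\norm{f}_p .
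\]

For the adjoint, let $h$ be supported in $S$ with $\norm{h}_{p'}\le1$. Let $(f_k)$ be a finite sequence with $\sq{f_k}_p\le1$, decomposed by Lemma~\ref{lem:smooth}(b). Then $\sum_k\omega_k|\ip{f_k,\psi_k^*h}|$ is at most
\[
\sum_k\int g_k^\sharp\,\one_{7S}\E_k|\psi_k^*h|+\sum_k\omega_k\big|\big\langle t_k^{-m}y_k,\big((t_k/\ell)^m\psi_k^*+\tilde\psi_k^*\big)h\big\rangle\big|+\sum_k\norm{\one_S\psi_ke_k}_p .
\]
The first term is at most $C_\varepsilon$, by Proposition~\ref{prop:cone} for the interior cubes that make up $7S$. The second is at most $C\varepsilon\mathcal S_*$ by \eqref{eq:tilde}. The third is at most $C$ by Lemma~\ref{lem:OD}.

Now \eqref{eq:locprinciple} gives $\mathcal S\le C_\varepsilon+C\varepsilon\mathcal S$ and $\mathcal S_*\le C_\varepsilon+C\varepsilon\mathcal S_*$, with constants independent of $\epsilon_0$. Choose $\varepsilon$ small and let $\epsilon_0\to0$.
\end{proof}

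\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi\in H^\infty_0(\Sigma_{\sigma'})$ and put $\varphi_k(z)=\varphi(t_k^{-m}z)\zeta(z)$. By \eqref{eq:repro}, \eqref{eq:diagcalc} and Proposition~\ref{prop:SF},
\[
|\ip{\varphi(A)f,h}|=\Big|\sum_k\ip{\varphi_k(t_k^mA)\psi_kf,\psi_k^*h}\Big|\lesssim\norm{\varphi}_\infty\sq{\psi_kf}_p\sq{\psi_k^*h}_{p'}\lesssim\norm{\varphi}_\infty\norm{f}_p\norm{h}_{p'}.\qedhere
\]
\end{proof}

\section{$L_{q,\mu}$-$L_{p,\gamma}$-maximal Regularity}\label{sec:MR}

\subsection{Homogeneous Boundary Conditions}

\begin{proof}[Proof of Corollaries~\ref{cor:LS} and~\ref{cor:equiv}]
For Corollary~\ref{cor:LS}, apply Theorem~\ref{thm:intro} to the operator $\lambda+A$ in Theorem~\ref{thm:known}(a). In Corollary~\ref{cor:equiv}, condition (i) says that $A$ is invertible and sectorial with $\omega(A)<\pi/2$. So (i)$\Rightarrow$(iii) is Theorem~\ref{thm:intro}. The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) and the formula for $D(A^\theta)$ were recalled in Section~\ref{ss:calc}.
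\end{proof}

In contrast to the abstract situation of \cite{MY}, the calculus is stable under small perturbations of the coefficients.

\begin{cor}
Let $A$ be as in Theorem~\ref{thm:intro} and let $\sigma'\in(\omega(A),\pi)$. There is $\eta>0$ with the following property. If $\tilde a_\alpha$ are coefficients with $\varepsilon:=\max_\alpha\norm{\tilde a_\alpha-a_\alpha}_\infty\le\eta$, then the corresponding operator $\tilde A$ with domain $D(A)$ has a bounded $H^\infty(\Sigma_{\sigma'})$-calculus, and
\[
\norm{\varphi(\tilde A)-\varphi(A)}\lesssim\varepsilon\norm{\varphi}_\infty,\qquad\varphi\in H^\infty_0(\Sigma_{\sigma'}).
\]
\end{cor}

\begin{proof}
Assume $\varepsilon>0$ and fix $\sigma\in(\omega(A),\sigma')$. We have $\norm{u}_{W^m_p(\dom,w_\gamma)}\lesssim\norm{(\lambda+A)u}_X$ for $|\arg\lambda|\le\pi-\sigma$. If $\eta$ is small, a Neumann series shows that $A_z=A+z\varepsilon^{-1}(\tilde A-A)$ satisfies the hypotheses of Theorem~\ref{thm:main} uniformly in $|z|<2\eta$. So the holomorphic function $z\mapsto\varphi(A_z)$ is bounded by $C\norm{\varphi}_\infty$ on this disc. Apply the Schwarz lemma at $z=\varepsilon$.
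\end{proof}

\begin{ex}
Let $\dom$ be bounded and convex. Let $\cA=-\sum a_{ij}\partial_i\partial_j$ have complex measurable coefficients with $\sum|a_{ij}-\delta_{ij}|^2\le k^2<1$. On $L_2(\dom)$ the Dirichlet Laplacian has domain $W^2_2\cap\mathring W^1_2$, and $\norm{\nabla^2u}_2\le\norm{\Delta u}_2$ there \cite[Chapter~3]{Gri}. Hence $\norm{(\cA+\Delta)(\lambda-\Delta_{\rm Dir})^{-1}}\le k$ for $\operatorname{Re}\lambda\ge0$. So the realization $A$ with this domain satisfies (i) in Corollary~\ref{cor:equiv}. It therefore has a bounded $H^\infty$-calculus, and we obtain the square root estimate
\[
D(A^{1/2})=\mathring W^1_2(\dom),\qquad\norm{A^{1/2}u}_2\eqsim\norm{\nabla u}_2 .
\]
\end{ex}

\subsection{Rough Dirichlet Data}
We return to the problem studied in \cite{Lin,LV}. Let $\dom$ be a bounded $C^2$-domain and let $m=2$. Let $p,q\in(1,\infty)$, $\gamma\in(-1,2p-1)\setminus\{p-1\}$ and $\mu\in(-1,q-1)$. Put $v_\mu(t)=|t|^\mu$, $\delta=1-\frac{1+\gamma}{2p}$, $X=L_p(\dom,w_\gamma)$ and
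\begin{align*}
\mathbb M&:=W^1_q(\R,v_\mu;X)\cap L_q(\R,v_\mu;W^2_p(\dom,w_\gamma)),\\
\mathbb B&:=F^\delta_{q,p}(\R,v_\mu;L_p(\partial\dom))\cap L_q(\R,v_\mu;B^{2\delta}_{p,p}(\partial\dom)).
\end{align*}
By \cite[Section~7]{LV}, the trace $\mathrm{tr}_{\partial\dom}:\mathbb M\to\mathbb B$ is bounded and has a bounded right inverse $\mathrm{ext}$.

\begin{cor}
Let $a_\alpha\in L_\infty(\dom;\C^{N\times N})$, and let $A$ be $\cA$ with domain $\{u\in W^2_p(\dom,w_\gamma):\mathrm{tr}_{\partial\dom}u=0\}$. If $-A$ generates an exponentially stable analytic semigroup on $X$, then
\[
\mathbb M\longrightarrow L_q(\R,v_\mu;X)\oplus\mathbb B,\qquad u\mapsto(\partial_tu+\cA u,\ \mathrm{tr}_{\partial\dom}u)
\]
is an isomorphism.
\end{cor}

\begin{proof}
The map is bounded. By Corollary~\ref{cor:equiv} and Section~\ref{ss:calc}, $\partial_t+A$ is invertible on $L_q(\R,v_\mu;X)$. This gives injectivity. As in \cite{Lin}, the function
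\[
u=\mathrm{ext}\,g+(\partial_t+A)^{-1}\big(f-(\partial_t+\cA)\,\mathrm{ext}\,g\big)
\]
solves the problem with data $(f,g)$.
\end{proof}

\end{document}
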